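\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}

\title{Imry--Ma phenomenon for dimers: disordered height functions are rough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The height function of the dimer model with independent random edge weights is predicted to be rough. We prove this on the square and hexagonal lattices, at every non-frozen slope, for every non-constant weight distribution whose logarithm has finite variance. The result extends to a class of attractive height models at non-integer slopes. This class contains the antiferroelectric six-vertex model, which is flat in the absence of disorder. A flat surface would break the translation symmetry of the lattice, and we exclude this by an Aizenman--Wehr argument in which the competing phases are translates of one another.
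\end{abstract}

\section{Introduction}

The \emph{dimer model} is a law on the perfect matchings of a graph. Each edge $e$ has a weight $w_e>0$, and the probability of a matching is proportional to the product of the weights of its edges. On a planar bipartite graph, matchings correspond to integer-valued \emph{height functions} $h$ on the faces, up to an additive constant. The model therefore describes a random surface, and a basic question is whether this surface is flat or rough.

For periodic weights the answer is due to Kenyon, Okounkov and Sheffield~\cite{KOS}. The possible slopes, measured per fundamental domain, fill a polygon with integer vertices. Slopes in its interior are called \emph{non-frozen}, and a surface of non-frozen slope can be flat only if that slope belongs to $\Z^2$. Sheffield~\cite{Sheffield} proved the same quantisation for convex nearest-neighbour potentials. For the square and hexagonal lattices the polygon has no interior integer point, so the surface is always rough.

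This paper concerns independent random weights. In physics this is a standard lattice model of flux lines in a dirty superconducting film. It is predicted to be rough, and even super-rough, with height variance of order $\log^2$ of the distance~\cite{CO,TD,Perret}. The methods above do not apply. There is no Fourier analysis of the Kasteleyn matrix, and Sheffield's argument needs a measure that is both translation invariant and positively associated. The quenched measure lacks the first property, and the annealed measure is not known to have the second. To our knowledge, roughness has been open for general weight distributions.

Let $\La_N$ be the set of faces in a block of $(2N+1)^2$ fundamental domains. Let $\mu^\tau_{N}$ be the dimer measure on height functions that equal $\tau$ outside $\La_N$. We measure the distance of $h$ from the planes of slope $s$ by
\[
 W_N(h)=\min_{u\in\R}\ \frac1{|\La_N|}\sum_{x\in\La_N}\big(h(x)-s\cdot x-u\big)^2 .
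\]

\begin{theorem}\label{thm:dimer}
Consider the dimer model on the square or hexagonal lattice with i.i.d.\ non-constant weights such that $\E(\log w_e)^2<\infty$. Fix a non-frozen slope $s$. For every $A<\infty$ there is $c>0$ such that, almost surely, for all large $N$,
\begin{equation}\label{eq:main}
 \sup_\tau\ \mu^\tau_{N}\big(W_N\le A\big)\le e^{-cN^2}.
\end{equation}
\end{theorem}

The weights may take only two values, and the boundary condition may depend on them. By the Borel--Cantelli lemma, for almost every choice of weights, $W_N\to\infty$ almost surely under every infinite-volume Gibbs measure. In particular, if the weights and the matching have a translation-invariant joint law of slope $s$, then the variance of $h(x)-h(0)$ under that law is unbounded in $x$.

Theorem~\ref{thm:dimer} is a case of a result about \emph{attractive height models}, which are defined in Section~\ref{sec:def}. In these models the gradient of $h$ along an edge $e$ takes one of two values, and a random field $\om_e$ favours one value over the other. For dimers, $\om_e=-\log w_e$.

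\begin{theorem}\label{thm:main}
Consider an attractive height model. Suppose the $\om_e$ are independent and non-constant, have finite variance, and have laws that depend periodically on $e$. Let $s\notin\Z^2$ be a non-frozen slope. Then for every $A<\infty$ there is $c>0$ such that, almost surely, \eqref{eq:main} holds for all large $N$.
\end{theorem}

This covers dimers on general periodic planar bipartite graphs. It also covers the six-vertex model with weights $\mathsf c\ge\max(\mathsf a,\mathsf b)$ and independent random fields on the arrows. When $\mathsf c>\mathsf a+\mathsf b$ and there is no disorder, that model is flat at zero polarisation~\cite{GP}. Theorem~\ref{thm:main} shows that arbitrarily weak disorder makes it rough.

The reason is as follows. Suppose that $h$ stays close to the plane $s\cdot x+\theta$. Since $h$ is integer-valued, its local statistics near $x$ reveal $s\cdot x+\theta$ modulo one. If $s\notin\Z^2$, the surface is thus a crystal, and translating it gives a different crystal. (The link between bounded fluctuations and broken translation symmetry is known from~\cite{AGL,Sheffield}.) Now apply the argument of Imry and Ma~\cite{IM}. In a box of side $N$, the disorder favours one crystal over the other by $N$ times a Gaussian variable. A wall between them costs at most a fixed multiple of $N$. So neither crystal is stable.

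Aizenman and Wehr~\cite{AW} made such arguments rigorous for spin systems. Our starting point is the work of Ayuso Ventura, Chiarini, Helmuth and Powell~\cite{ACHP}. They ran the Aizenman--Wehr argument for the hard-core model, using lattice symmetries to exchange the even and odd phases. We take this idea from them, along with the comparison of a boundary estimate and a martingale estimate.

Three features of height functions call for further work. First, there is no analogue of the even and odd Gibbs measures, because heights are unbounded. We instead pin the surface weakly to a plane, and prove that the resulting edge probabilities are determined by the disorder and the plane. This is the only use of attractivity. Second, a perfect matching has no vacancies, so one cannot change the boundary condition by emptying a layer. We use a random flattening whose cost obeys a law of large numbers. Third, equality of edge probabilities in the two crystals is not yet a contradiction. We recover the whole law from the fact that partition functions are affine in each weight.

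\subsection{Future Directions and Broader Context}

Our proof gives no rate of divergence, so it does not reach the predicted $\log^2$ law. It does not separate thermal fluctuations from those caused by the disorder, and it does not treat zero temperature. It would also be interesting to remove attractivity, so as to include interacting dimers with columnar order.

Rigorous work on disordered dimers has mostly used special structure, such as disorder that varies in one direction only~\cite{BPZ,MT} or integrable Gamma weights~\cite{DVP}. For disordered Gaussian height models, delocalisation at high temperature is proved in~\cite{GS,DEG}. The closest earlier use of the Aizenman--Wehr method is by Bovier and K\"ulske~\cite{BK}, who exclude covariant states for a two-dimensional solid-on-solid model. There the disorder is independent at different heights, so the competing phases are vertical shifts of one surface. In our setting a vertical shift does not change the energy at all. Related results on surfaces in random media appear in~\cite{DEHP,CDFL}, and quantitative Imry--Ma bounds for spin systems in~\cite{DHP}.

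\section{Preliminaries}

\subsection{Notation and basic definitions}\label{sec:def}

Let $V=\Z^2\times\{1,\dots,k\}$, with $\Z^2$ acting by translations. For $x=(z,i)$ write $\|x\|=\|z\|_\infty$ and $s\cdot x=s\cdot z$. Put $\La_N=\{x:\|x\|\le N\}$, and let $[f]_N$ be the average of $f$ over $\La_N$.

Fix a connected, locally finite, translation-invariant graph on $V$. Give each edge an orientation $e=(x,y)$ and an integer $\ell_e$, both translation invariant, and set
\[
 n_e(h)=h(y)-h(x)-\ell_e .
\]
A \textbf{height function} is a map $h:V\to\Z$ with $n_e(h)\in\{0,1\}$ for all $e$. The pointwise maximum $h\vee h'$ and minimum $h\wedge h'$ of two height functions are height functions.

An \textbf{attractive height model} has formal Hamiltonian
\[
 H_\om(h)=\sum_{z\in\Z^2}U\big(h(\cdot+z)\big)+\sum_e\om_e\,n_e(h),
\]
where $U$ is a real function of finitely many of the $n_e$ satisfying
\[
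 U(h\vee h')+U(h\wedge h')\le U(h)+U(h').
\]
Fix $r\ge1$ such that each term of $H_\om$ involves only sites within distance $r$ of each other. The measure $\mu^\tau_N$ gives weight proportional to $e^{-H_\om(h)}$ to the height functions equal to $\tau$ off $\La_N$. A measure is \textbf{Gibbs in $\La_N$} if its conditional law given $h=\tau$ off $\La_N$ is $\mu_N^\tau$. It is \textbf{Gibbs} if this holds for all $N$. We write $|\om|_x=\sum_{e\ni x}|\om_e|$.

A slope $s\in\R^2$ is \textbf{non-frozen} if there is $\bar h:V\to\R$ with
\[
 \bar h(x+z)=\bar h(x)+s\cdot z\quad(z\in\Z^2),\qquad 0<n_e(\bar h)<1\quad\text{for all }e .
\]

For dimers, $V$ is the set of faces, and dual edges are oriented with the white vertex on their left. Take $U=0$, and let $-\ell_e$ indicate whether $e$ crosses a fixed periodic matching. Then $n_e$ indicates whether $e$ crosses a dimer. For the square and hexagonal lattices, with their smallest colour-preserving fundamental domains, the non-frozen slopes form the interior of a unit lattice square and of a unit lattice triangle. So Theorem~\ref{thm:main} implies Theorem~\ref{thm:dimer}.

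For the six-vertex model, take $V=\Z^2$, edges $(x,x+e_i)$, $\ell_e=0$, and
\[
 U(h)=\log(\mathsf c/\mathsf a)\,|h(e_1+e_2)-h(0)-1|+\log(\mathsf c/\mathsf b)\,|h(e_1)-h(e_2)| .
\]
This is attractive when $\mathsf c\ge\max(\mathsf a,\mathsf b)$. Zero polarisation is the slope $(\frac12,\frac12)$.

\subsection{Planes and the cost of pinning}

From now on we fix a model, a disorder law and a slope as in Theorem~\ref{thm:main}. Constants may depend on these. Let $\Gamma$ be the closure of $\{s\cdot z:z\in\Z^2\}$ in $\R/\Z$. Let the \textbf{offset} $\theta$ have Haar law on $\Gamma$, independently of $\om$, and represent it in $[0,1)$. Define
\[
 g_x=h(x)-\bar h(x)-\theta,\qquad \varphi=\lfloor\bar h+\theta\rfloor .
\]
Given $\theta$, we identify $h$ with $g$. Rounding down preserves the constraints $0\le n_e\le1$, so $\varphi$ is a height function. Translation by $z$ shifts $\om$ and $g$, and adds $s\cdot z$ to $\theta$ modulo one. The law of $(\om,\theta)$ is invariant. It is also ergodic, being the product of a mixing action and an ergodic one.

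Write $\nu_N=\mu_N^\varphi$ and $Q^t_N=[(g-t)^2]_N$. For $\eps\ge0$ and $t\in\R$, the limit
\begin{equation}\label{eq:I}
 I(\eps,t)=-\lim_{N\to\infty}\frac1{|\La_N|}\log\nu_N\big(e^{-\eps|\La_N|Q_N^t}\big)
\end{equation}
exists almost surely and in $L^1$, and is deterministic. To see this, let $R$ be a rectangle of sites, and put
\[
 Z_R(\eps)=\sum_h\exp\Big(H_\om(\varphi)-H_\om(h)-\eps\sum_{x\in R}(g_x-t)^2\Big).
\]
The sum is over $h$ that differ from $\varphi$ only at distance greater than $r$ from $R^c$. Then $\log Z_R$ is stationary, superadditive under partitions into rectangles, and has $L^1$ norm $O(|R|)$. By the superadditive ergodic theorem~\cite{AK}, $|R|^{-1}\log Z_R$ converges to a constant along the boxes $\La_{N+r}$. The expectation in \eqref{eq:I} is $Z_R(\eps)/Z_R(0)$ for $R=\La_{N+r}$, up to a factor $e^{O(N)}$. We use \eqref{eq:I} for only countably many $(\eps,t)$, and discard the null set where it fails.

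The function $I(\cdot,t)$ is concave and vanishes at $0$. Hence
\[
 \kappa(t)=\lim_{\eps\downarrow0}\frac{I(\eps,t)}{\eps}=\sup_{\eps>0}\frac{I(\eps,t)}{\eps}\in[0,\infty]
\]
exists. By Markov's inequality, for each $a<\kappa(t)$ there is $c>0$ such that, almost surely,
\begin{equation}\label{eq:chernoff}
 \nu_N(Q_N^t\le a)\le e^{-cN^2}\qquad\text{for all large }N .
\end{equation}
Since $I(\eps,t)\le I(2\eps,t')+2\eps(t-t')^2$, the function $\kappa$ is either finite everywhere or infinite everywhere. Expanding the square in \eqref{eq:I} shows that $I(\eps,t)/\eps-t^2$ is concave in $t$. So if $\kappa$ is finite, then $\kappa(t)-t^2$ is concave.

\subsection{Two classical results}

Let $m$ be a nonnegative weight on a finite distributive lattice, satisfying $m(a)m(b)\le m(a\vee b)m(a\wedge b)$. The Ahlswede--Daykin inequality~\cite{AD} states that for all subsets $\mathcal A,\mathcal B$,
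\begin{equation}\label{eq:AD}
 m(\mathcal A)\,m(\mathcal B)\le m(\mathcal A\vee\mathcal B)\,m(\mathcal A\wedge\mathcal B).
\end{equation}
Here $\mathcal A\vee\mathcal B=\{a\vee b:a\in\mathcal A,b\in\mathcal B\}$, and similarly for $\wedge$. By attractivity, this applies to $\nu_N$ multiplied by any positive single-site factors.

We also use the martingale central limit theorem~\cite[Chapter~3]{HH}. Let $(X_{M,i})_i$ be martingale differences whose conditional variances have a sum converging in probability to a constant $b^2$. If $\sum_i\E[X_{M,i}^2\mathbf 1_{|X_{M,i}|>\delta}]\to0$ for every $\delta>0$, then $\sum_iX_{M,i}$ converges in law to $\mathcal N(0,b^2)$.

\section{Proof of the main theorem}

The main task is to show that $\kappa$ is infinite. Assuming it is finite, we construct a flat Gibbs measure (Lemma~\ref{lem:state}) and compare it with the one whose offset has been moved by a lattice translation. We then show that, when the disorder in a box of side $M$ is resampled,
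\begin{itemize}
\item the difference of their free energies changes by at most a deterministic multiple of $M$, with probability tending to one (Lemma~\ref{lem:boundary});
\item this change has Gaussian fluctuations of order $M$, unless the two measures give the same law to the gradient (Lemma~\ref{lem:gauss}).
\end{itemize}

The first lemma lets us replace an arbitrary boundary condition by $\varphi$. Let $F_N$ be the event that $h=\varphi$ on $\La_{N+r}\setminus\La_N$.

\begin{lemma}\label{lem:flat}
Fix $D<\infty$ and $t\in\R$. There is $C<\infty$ such that the following holds for all large $M$, all $\theta$, all $\om$ with $[|\om|^2]_M\le D$, and all $\mu$ that are Gibbs in $\La_M$.
\begin{enumerate}
\item[(i)] Let $N=M-\lceil M^{2/3}\rceil$, and let $\mathcal A\subset\{[g^2]_M\le D\}$ be an event. There is a set $\mathcal A'$ of height functions equal to $\varphi$ off $\La_N$ such that
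\[
 \nu_N(\mathcal A')\ge e^{-CM^{7/4}}\mu(\mathcal A).
\]
For every $g'\in\mathcal A'$ there is $g\in\mathcal A$ with
\[
 Q^t_N(g')\le Q^t_M(g)+CM^{-1/6},\qquad [\,|g'-g|\,]_M\le CM^{-1/6}.
\]
\item[(ii)] If $\mu([g^2]_M\le D)\ge0.99$, then $\mu(F_N)\ge e^{-CM}$ for at least four fifths of the integers $N\in[M/3,2M/3]$.
\end{enumerate}
\end{lemma}

Let $\Delta$ be a finite set of edges. A \textbf{resampling} of $\om$ on $\Delta$ is a field $\om'$ obtained by replacing $(\om_e)_{e\in\Delta}$ with a copy independent of all other variables. For any $\om'$ equal to $\om$ off $\Delta$, put
\[
 L_{\om'}=\exp\Big(-\sum_{e\in\Delta}(\om'_e-\om_e)n_e\Big),\qquad
 \mu^{\om'}(\,\cdot\,)=\frac{\mu(\,\cdot\,L_{\om'})}{\mu(L_{\om'})} .
\]
If $\mu$ is Gibbs for $\om$, then $\mu^{\om'}$ is Gibbs for $\om'$.

\begin{lemma}\label{lem:state}
Suppose $\kappa$ is finite. There is a random probability measure $\mu$, defined jointly with $(\om,\theta)$, with the following properties.
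\begin{enumerate}
\item[(a)] The law of $(\om,\theta,\mu)$ is translation invariant, and $\mu$ is almost surely Gibbs for $\om$.
\item[(b)] If $\om'$ is a resampling on a finite set, then $(\om',\theta,\mu^{\om'})$ has the same law as $(\om,\theta,\mu)$.
\item[(c)] If $g$ is sampled from $\mu$, then $[g]_M$ and $[g^2]_M$ converge in probability to constants. We call the first constant $\bar g$.
\item[(d)] There are measurable functions $p_e$ with $\mu(n_e)=p_e(\om,\theta)$ almost surely.
\end{enumerate}
\end{lemma}

Properties (a) and (b) say that $\mu$ is a sample from a covariant \emph{metastate}~\cite{AW,NS}.

We now use the spatial symmetry. Since $s\notin\Z^2$, there is $z\in\Z^2$ with $\alpha=s\cdot z\notin\Z$. As $\alpha\in\Gamma$ modulo one, the pair $(\om,\theta+\alpha)$ has the same law as $(\om,\theta)$. Given $(\om,\theta)$, sample $\mu'$ independently of $\mu$, in such a way that $(\om,\theta+\alpha,\mu')$ has the law of $(\om,\theta,\mu)$. Both measures are Gibbs for the same disorder. Define
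\[
 \Psi(\om')=\log\mu(L_{\om'})-\log\mu'(L_{\om'}).
\]
Let $\Delta_M$ be the set of edges that start in $\La_{M-r}$. In the next two lemmas $\kappa$ is assumed finite, and $\om',\om''$ are independent resamplings of $\om$ on $\Delta_M$.

\begin{lemma}\label{lem:boundary}
There is $C<\infty$ such that $\P(|\Psi(\om')|\le CM)\to1$ as $M\to\infty$.
\end{lemma}

\begin{lemma}\label{lem:gauss}
There is $b\ge0$ such that $(\Psi(\om')-\Psi(\om''))/M$ converges in law to $\mathcal N(0,b^2)$. If $b=0$, then almost surely $(n_e)_e$ has the same law under $\mu$ and under $\mu'$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Lemmas~\ref{lem:flat}--\ref{lem:gauss}]
Suppose $\kappa$ is finite. A non-degenerate Gaussian variable is unbounded, so Lemmas~\ref{lem:boundary} and~\ref{lem:gauss} force $b=0$. Thus $\mu$ and $\mu'$ agree on functions of $(n_e)_e$. One such function is
\[
 f_M=\exp\big(2\pi i\,[h-\bar h]_M\big),
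\]
since it is unchanged when an integer is added to $h$. By Lemma~\ref{lem:state}(c),
\[
 \mu(f_M)\to e^{2\pi i(\bar g+\theta)},\qquad \mu'(f_M)\to e^{2\pi i(\bar g+\theta+\alpha)}
\]
in probability. This contradicts $\alpha\notin\Z$. Hence $\kappa$ is infinite everywhere.

Now fix $A$. The function $\bar h(x)-s\cdot x$ is bounded. So there is $D$ such that $W_M\le A$ implies $[(g-j)^2]_M\le D$ for some integer $j$. Enlarge $D$ so that, almost surely, $[|\om|^2]_M\le D$ for large $M$. Given $\tau$, only $O(M)$ values of $j$ can occur, because height functions are uniformly Lipschitz. Subtracting $j$ from $\tau$ and applying Lemma~\ref{lem:flat}(i) with $t=0$ gives
\[
 \sup_\tau\mu^\tau_M(W_M\le A)\le CM\,e^{CM^{7/4}}\,\nu_N(Q^0_N\le D+1),\qquad N=M-\lceil M^{2/3}\rceil .
\]
By \eqref{eq:chernoff}, the right side is almost surely at most $e^{-cM^2}$ for large $M$. The left side does not depend on $\theta$, so this holds for almost every $\om$.
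\end{proof}

\section{Proofs of the main lemmas}

\subsection{Flattening along a contour}

We truncate the height function between two cones. This is a standard device in variational principles for tilings, see~\cite{CKP,Sheffield}. Here we need its cost to within a constant factor.

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Take $N$ as in (i) or (ii), and let $d_N(x)$ be the distance from $\|x\|$ to the interval $[N,N+r]$. Choose $\eta>0$ with $\eta r\le\min_e\min\{n_e(\bar h),1-n_e(\bar h)\}$. Then
\[
 \varphi^\pm=\lfloor\bar h+\theta\pm\eta d_N\rfloor
\]
are height functions, and $\varphi^-\le\varphi\le\varphi^+$. For $h$ with $[g^2]_M\le D$, define
\[
 T_Nh=(h\wedge\varphi^+)\vee\varphi^-\ \text{ on }\La_M,\qquad T_Nh=h\ \text{ off }\La_M .
\]
Let $B=B_N(h)$ be the set where $T_Nh\ne h$. For $x\in B$, the new height lies between $h(x)$ and $\varphi(x)$, and
\begin{equation}\label{eq:B}
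 |g_x|\ge\eta\,d_N(x).
\end{equation}

The function $g$ is uniformly Lipschitz. If $|g_x|=a$ is large and $x\in\La_M$, then $|g|\ge a/2$ on at least $c\min(a,M)^2$ sites of $\La_M$. Hence $\max_{\La_M}|g|\le C\sqrt M$. By \eqref{eq:B}, $B$ lies within distance $C\sqrt M$ of $\La_{N+r}\setminus\La_N$. It follows that $|B|\le CM^{3/2}$ and $B\subset\La_{M-r}$. In particular $T_Nh$ is a height function, and it belongs to $F_N$.

Define the cost
\[
 c_N(h)=\sum_{x\in B}\big(1+d_N(x)+|\om|_x\big).
\]
We claim that if $\mathcal A\subset\{[g^2]_M\le D,\ c_N\le\lambda\}$, then
\begin{equation}\label{eq:map}
 \mu(T_N\mathcal A)\ge e^{-C(\lambda+M)}\mu(\mathcal A).
\end{equation}
The number of sets $B\subset\La_M$ with $\sum_{x\in B}(1+d_N(x))\le\lambda$ is at most
\[
 e^\lambda\prod_{x\in\La_M}\big(1+e^{-d_N(x)}\big)\le e^{\lambda+CM}.
\]
Given $B$ and $T_Nh$, the function $h$ is determined by the values $n_e(h)$ on edges touching $B$. This leaves at most $e^{C\lambda}$ possibilities. Also $|H_\om(T_Nh)-H_\om(h)|\le C\lambda$. Conditioning on the heights outside $\La_M$ and using the Gibbs property proves \eqref{eq:map}.

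For (i), \eqref{eq:B} and the Cauchy--Schwarz inequality give
\[
 c_N(h)\le C\sum_{x\in B}(1+|g_x|+|\om|_x)\le C|B|^{1/2}M\le CM^{7/4}.
\]
Let $\mathcal A'$ consist of the elements of $T_N\mathcal A$, restricted to $\La_N$ and extended by $\varphi$. Given $F_N$, the heights in $\La_N$ have law $\nu_N$. So $\nu_N(\mathcal A')\ge\mu(T_N\mathcal A)$, and \eqref{eq:map} gives the probability bound. In $\La_M$, the fields $g'$ and $g$ differ at $O(M^{5/3})$ sites. At each of these, $(g'_x-t)^2\le(g_x-t)^2+C$ and $|g'_x-g_x|\le|g_x|+1$. The remaining two bounds follow, the second by Cauchy--Schwarz.

For (ii), \eqref{eq:B} shows that a site $x$ belongs to $B_N(h)$ for at most $C(1+|g_x|)$ values of $N$. Therefore
\[
 \sum_{M/3\le N\le 2M/3}c_N(h)\le C\sum_{x\in\La_M}(1+|g_x|)(1+|g_x|+|\om|_x)\le CM^2 .
\]
So there is $C'$ such that each $h$ with $[g^2]_M\le D$ has $c_N(h)\le C'M$ for at least $99\%$ of these $N$. The average over $N$ of $\mu([g^2]_M\le D,\ c_N\le C'M)$ is then at least $0.98$. This probability is thus at least $1/2$ for four fifths of the values of $N$, and \eqref{eq:map} completes the proof.
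\end{proof}

\subsection{Selecting a flat state}

Selecting covariant states by a vanishing perturbation goes back to~\cite{AW}. To prove (d) we use \eqref{eq:AD}, in a role similar to that of cluster swapping in~\cite{Sheffield}.

\begin{proof}[Proof of Lemma~\ref{lem:state}]
Since $\kappa(t)-t^2$ is concave, we can fix $t$ at which $\kappa$ is differentiable. Set $\bar g=t-\kappa'(t)/2$.

\subsubsection*{Step 1}
We show that the following holds for almost every $(\om,\theta)$. Suppose that, along a sequence of values of $N$, the sets $\mathcal A_N,\mathcal B_N$ of height functions equal to $\varphi$ off $\La_N$ satisfy
\begin{equation}\label{eq:adm}
 \nu_N(\mathcal A_N),\ \nu_N(\mathcal B_N)\ge e^{-o(N^2)},\qquad Q_N^t\le\kappa(t)+o(1)\ \text{ on }\mathcal A_N\cup\mathcal B_N .
\end{equation}
Let $\gamma>0$. Then it is impossible that $[g]_N\ge\bar g+\gamma$ throughout $\mathcal A_N\vee\mathcal B_N$ for all these $N$. Likewise, it is impossible that $[g]_N\le\bar g-\gamma$ throughout $\mathcal A_N\wedge\mathcal B_N$.

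Assume the first alternative, and take rational $\eps,u>0$. On $\mathcal A_N\vee\mathcal B_N$,
\[
 Q^t_N=Q_N^{t+u}+2u([g]_N-t)-u^2\ge Q_N^{t+u}+2u\gamma-u\kappa'(t)-u^2 .
\]
Apply \eqref{eq:AD} to the weight $m=\nu_N\,e^{-\eps|\La_N|Q_N^t}$. Bound its left side by \eqref{eq:adm}, bound $m(\mathcal A_N\vee\mathcal B_N)$ by the last display, and bound $m(\mathcal A_N\wedge\mathcal B_N)$ by the total mass. By \eqref{eq:I},
\[
 2\eps\kappa(t)\ge I(\eps,t+u)+\eps\big(2u\gamma-u\kappa'(t)-u^2\big)+I(\eps,t).
\]
Dividing by $\eps$ and letting $\eps\downarrow0$ gives
\[
 0\ge\kappa(t+u)-\kappa(t)-u\kappa'(t)+2u\gamma-u^2=2u\gamma+o(u).
\]
This is false for small $u$. The second alternative is excluded in the same way, with $u<0$.

\subsubsection*{Step 2}
We construct $\mu$ and prove (a) and (b). Let $\nu_{N,\eps}$ be the probability measure proportional to $\nu_N\,e^{-\eps|\La_N|Q_N^t}$. The function
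\[
 \eps\mapsto-|\La_N|^{-1}\log\nu_N\big(e^{-\eps|\La_N|Q_N^t}\big)
\]
is concave, vanishes at zero, and has derivative $\nu_{N,\eps}(Q_N^t)$. Hence
\[
 \limsup_{N\to\infty}\E\,\nu_{N,\eps}(Q_N^t)\le I(\eps,t)/\eps\le\kappa(t).
\]
Choose $\eps_j\to0$ and $N_j\to\infty$ with $\E\,\nu_{N_j,\eps_j}(Q^t_{N_j})\le\kappa(t)+1/j$. Translate the triple $(\om,\theta,\nu_{N_j,\eps_j})$ by an independent uniform point of $[-N_j,N_j]^2\cap\Z^2$. We regard its last entry as a measure on fields $g\in\R^V$, with the weak topology.

The second moment of each $g_x$ is bounded in $j$, so the laws of these triples are tight. Let $(\om,\theta,\mu)$ have a subsequential limit law. It is translation invariant, and its first two entries have the original law. In a fixed box, the pinning term changes conditional probabilities by a factor $\exp(O(\eps_j(1+|g_o|)))$, where $o$ is any fixed site. The unpinned conditional probabilities are continuous in $(\om,g)$. So $\mu$ is Gibbs, which proves (a).

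Property (b) holds exactly for each $j$. It passes to the limit because $(\om,\om',\mu)\mapsto\mu^{\om'}$ is continuous. Finally, Fatou's lemma and translation invariance give
\begin{equation}\label{eq:second}
 \E\,\mu(Q_M^t)\le\kappa(t)\qquad\text{for all }M .
\end{equation}

\subsubsection*{Step 3}
We prove (c). Sample $g$ from $\mu$. By Lemma~\ref{lem:flat}(i) and \eqref{eq:chernoff}, $\P(Q^t_M\le a)\to0$ for every $a<\kappa(t)$. Together with \eqref{eq:second}, this shows that $Q_M^t\to\kappa(t)$ in $L^1$. Choose $\delta_M\to0$ with $\P(Q^t_M\le\kappa(t)+\delta_M)\to1$.

Suppose $\P([g]_M\ge\bar g+2\gamma)\ge\delta$ for infinitely many $M$, where $\gamma,\delta>0$. Then, with positive probability, there are infinitely many $M$ such that
\[
 \mu\big(Q_M^t\le\kappa(t)+\delta_M,\ [g]_M\ge\bar g+2\gamma\big)\ge\delta/4 .
\]
Lemma~\ref{lem:flat}(i) turns these events into sets $\mathcal A_N$ that satisfy \eqref{eq:adm} and on which $[g]_N\ge\bar g+\gamma$. This contradicts Step~1 with $\mathcal B_N=\mathcal A_N$. Downward deviations are treated in the same way. Thus $[g]_M\to\bar g$ in probability, and $[g^2]_M=Q_M^t+2t[g]_M-t^2$ converges as well.

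After enlarging $\delta_M\to0$, the event
\[
 \mathcal T_M=\{Q_M^t\le\kappa(t)+\delta_M,\ |[g]_M-\bar g|\le\delta_M\}
\]
has probability tending to one.

\subsubsection*{Step 4}
We prove (d). Let $\mu_1,\mu_2$ be copies of $\mu$ that are conditionally independent given $(\om,\theta)$. Sample $g^1,g^2$ independently from them. Let $\chi_x$ be the indicator that $\mu_1(g_x)>\mu_2(g_x)$. By translation invariance,
\[
 3\gamma:=\E\big[\chi\,(g^1-g^2)\big]_M=\frac1k\sum_{x\in\La_0}\E\big(\mu_1(g_x)-\mu_2(g_x)\big)_+
\]
does not depend on $M$. Suppose $\gamma>0$. The variables $[\chi(g^1-g^2)]_M$ are bounded in $L^2$, so they exceed $2\gamma$ with probability at least some $\delta>0$. With positive probability, there are then infinitely many $M$ such that
\[
 \mu_1\otimes\mu_2\big(g^1,g^2\in\mathcal T_M,\ [\chi g^1]_M\ge[\chi g^2]_M+2\gamma\big)\ge\delta/4 .
\]
Fix such a realisation of $(\om,\theta,\mu_1,\mu_2)$. This also fixes $\chi$. Let $a$ be the least number for which
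\[
 \mathcal B=\mathcal T_M\cap\{[\chi g]_M\le a\}
\]
has $\mu_2(\mathcal B)\ge\delta/8$. Then $\mu_2(\mathcal T_M,\ [\chi g]_M<a)\le\delta/8$, and so
\[
 \mathcal A=\mathcal T_M\cap\{[\chi g]_M\ge a+2\gamma\}
\]
has $\mu_1(\mathcal A)\ge\delta/8$. For any $g\in\mathcal A$ and $g'\in\mathcal B$,
\[
 [g\vee g']_M\ge[\chi g+(1-\chi)g']_M\ge[g']_M+2\gamma\ge\bar g+2\gamma-\delta_M .
\]
Apply Lemma~\ref{lem:flat}(i) to $(\mu_1,\mathcal A)$ and to $(\mu_2,\mathcal B)$. This gives sets that satisfy \eqref{eq:adm}, with $[g]_N\ge\bar g+\gamma$ on $\mathcal A_N\vee\mathcal B_N$. Step~1 rules this out.

Hence $\gamma=0$. By symmetry, $\mu_1(g_x)=\mu_2(g_x)$ almost surely for every $x$, so $\mu(g_x)$ is a function of $(\om,\theta)$. Since $n_e=g_y-g_x+n_e(\bar h)$ for $e=(x,y)$, this proves (d).
\end{proof}

\subsection{Controlling the effect of boundary conditions}

\begin{proof}[Proof of Lemma~\ref{lem:boundary}]
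View $\mu$, $\mu^{\om'}$, $\mu'$ and $(\mu')^{\om'}$ as Gibbs measures on height functions. For all four, define $g$, $\varphi$ and $F_N$ using the same offset $\theta$. For the last two, this changes $g$ by a constant of size at most one.

By Lemma~\ref{lem:state}(b),(c) and the law of large numbers, there is a deterministic $D$ with the following property. With probability tending to one, each of the four measures, with its own disorder, satisfies the hypotheses of Lemma~\ref{lem:flat}(ii) in $\La_{3M}$. Each measure excludes at most one fifth of the integers in $[M,2M]$. So there is $N\in[M,2M]$ for which all four give $F_N$ probability at least $e^{-CM}$.

Let $\nu_N$ be taken with disorder $\om$. The function $L_{\om'}$ depends only on heights in $\La_N$. Conditioning on $F_N$ gives
\[
 \mu(L_{\om'})\ge\mu(F_N)\,\nu_N(L_{\om'}),\qquad
 \frac1{\mu(L_{\om'})}=\mu^{\om'}(L_{\om'}^{-1})\ge\frac{\mu^{\om'}(F_N)}{\nu_N(L_{\om'})} .
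\]
Thus $|\log\mu(L_{\om'})-\log\nu_N(L_{\om'})|\le CM$. The same bound holds for $\mu'$, with the same $\nu_N$. Subtracting proves the lemma.
\end{proof}

\subsection{Gaussian fluctuations}

The martingale decomposition below follows~\cite{AW,ACHP}.

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Let $\P_e$ be the law of $\om_e$. Write $\E_e$ for integration over the resampled coordinate $\om'_e$.

\subsubsection*{Step 1}
We identify the effect of a single coordinate. Let $\om'$ be a resampling on any finite set $\Delta$, and let $e\in\Delta$. By Lemma~\ref{lem:state}(b),(d), almost surely
\[
 \mu^{\om'}(n_e)=p_e(\om',\theta),\qquad (\mu')^{\om'}(n_e)=p_e(\om',\theta+\alpha).
\]
Since $n_e\in\{0,1\}$, replacing $\om'_e$ by $a\in\R$ increases $\Psi(\om')$ by
\[
 J_e(\om',\theta,a)=\log\frac{1+p_e(\om',\theta)\,(e^{\om'_e-a}-1)}{1+p_e(\om',\theta+\alpha)\,(e^{\om'_e-a}-1)} .
\]
Note that $|J_e|\le|\om'_e-a|$. Consequently
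\begin{equation}\label{eq:j}
 \Psi(\om')-\E_e\Psi(\om')=j_e(\om',\theta),\qquad j_e:=-\int J_e(\,\cdot\,,\,\cdot\,,a)\,\P_e(da).
\end{equation}
The field $(j_e)$ is stationary and square integrable, and it does not depend on $\Delta$. By \eqref{eq:j}, $\E_ej_e=0$.

\subsubsection*{Step 2}
We prove the limit theorem. Order the edges in a translation-invariant way: lexicographically by the $\Z^2$ coordinate of the starting point, and then by a fixed order within each fundamental domain. Take $\Delta=\Delta_M$. Condition on $(\om,\theta,\mu,\mu')$, and reveal $(\om'_e)_{e\in\Delta}$ in this order.

By \eqref{eq:j}, the martingale increment $Y_e$ of $\Psi(\om')$ at $e$ is obtained by integrating $j_e(\om',\theta)$ over the coordinates $f>e$ in $\Delta$. Let $X_e$ be obtained by integrating it over \emph{all} coordinates $f>e$. Then $X_e$ is a stationary function of $(\om',\theta)$, and the $X_e$ are martingale differences for the same filtration.

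Both integrations are contractions of $L^2$, and they agree on functions of $\theta$ and $\om'_\Delta$. Approximating $j_e$ by functions of $\theta$ and finitely many coordinates shows that $\|Y_e-X_e\|_2\to0$ as the distance from $e$ to $\Delta^c$ grows. These norms are also uniformly bounded. By orthogonality,
\[
 \Big\|\sum_{e\in\Delta_M}(Y_e-X_e)\Big\|_2^2=o(M^2).
\]
The conditional variances $\E_eX_e^2$ form a stationary field. By the ergodic theorem,
\[
 \frac1{M^2}\sum_{e\in\Delta_M}\E_eX_e^2\ \longrightarrow\ \frac{b^2}2:=4\sum_{e\text{ starts in }\La_0}\E X_e^2\qquad\text{in }L^1 .
\]
Stationarity also gives the Lindeberg condition for $X_e/M$.

Now reveal $\om'$ and then $\om''$. The variables $\Psi(\om')$ and $\Psi(\om'')$ have the same conditional mean. So their difference is the sum of the two sequences of increments, with the second negated. The martingale central limit theorem gives the limit $\mathcal N(0,b^2)$.

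\subsubsection*{Step 3}
Suppose $b=0$, so that every $X_e$ vanishes. We show that every $j_e$ vanishes. For finite $\Delta$, put $\bar\Psi=\E[\Psi(\om')\mid\theta,\om'_\Delta]$. Given $\theta$, its martingale increments are
\[
 \E[j_e\mid\theta,\ \om'_f:f\in\Delta,\,f\le e]=\E[X_e\mid\theta,\ \om'_f:f\in\Delta,\,f\le e]=0 .
\]
So $\bar\Psi$ depends only on $\theta$. By \eqref{eq:j},
\[
 \E[j_e\mid\theta,\om'_\Delta]=\bar\Psi-\E_e\bar\Psi=0\qquad(e\in\Delta).
\]
The pair $(\om',\theta)$ has the law of $(\om,\theta)$ for every $\Delta$. Letting $\Delta$ exhaust the edges gives $j_e=0$ almost surely.

\subsubsection*{Step 4}
Fix a finite $\Delta$. By Step~3 and \eqref{eq:j}, for almost every $(\om,\theta,\mu,\mu')$ the function $\Psi$ is almost everywhere constant in $\om'_\Delta$. It is continuous, so it is constant on $\prod_{e\in\Delta}\operatorname{supp}\P_e$. This set almost surely contains $\om_\Delta$, where $\Psi$ vanishes. Therefore the polynomials
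\[
 \mu\Big(\prod_{e\in\Delta}\zeta_e^{\,n_e}\Big)\qquad\text{and}\qquad\mu'\Big(\prod_{e\in\Delta}\zeta_e^{\,n_e}\Big)
\]
agree whenever each $\zeta_e$ lies in $\{e^{\om_e-a}:a\in\operatorname{supp}\P_e\}$. Each of these sets has at least two points, and both polynomials have degree at most one in each variable. So the polynomials are equal. Their coefficients are the laws of $(n_e)_{e\in\Delta}$ under $\mu$ and $\mu'$. Since $\Delta$ was arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AD} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 183--185.

\bibitem{AGL} M.~Aizenman, S.~Goldstein and J.~L. Lebowitz. Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. \emph{J. Stat. Phys.} 103 (2001), 601--618.

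\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.

\bibitem{AK} M.~A. Akcoglu and U.~Krengel. Ergodic theorems for superadditive processes. \emph{J. Reine Angew. Math.} 323 (1981), 53--67.

\bibitem{ACHP} I.~Ayuso Ventura, L.~Chiarini, T.~Helmuth and E.~Powell. Imry-Ma phenomenon for the hard-core model on $\Z^2$. arXiv:2601.05798.

\bibitem{BK} A.~Bovier and C.~K\"ulske. There are no nice interfaces in $(2+1)$-dimensional SOS models in random media. \emph{J. Stat. Phys.} 83 (1996), 751--759.

\bibitem{BPZ} A.~Bufetov, L.~Petrov and P.~Zografos. Domino tilings of the Aztec diamond in random environment and Schur generating functions. Preprint, 2025.

\bibitem{CO} J.~L. Cardy and S.~Ostlund. Random symmetry-breaking fields and the XY model. \emph{Phys. Rev. B} 25 (1982), 6899.

\bibitem{CDFL} C.~Chalhoub, P.~Dario, C.~Faipeur and A.~Le Ny. Delocalisation and scaling limit for the disordered long-range Discrete Gaussian Chain. arXiv:2609.18786.

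\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14 (2001), 297--346.

\bibitem{DEG} P.~Dario, D.~van Engelenburg and C.~Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743.

\bibitem{DHP} P.~Dario, M.~Harel and R.~Peled. Quantitative disorder effects in low-dimensional spin systems. \emph{Comm. Math. Phys.} 405 (2024), 212.

\bibitem{DEHP} B.~Dembin, D.~Elboim, D.~Hadas and R.~Peled. Minimal surfaces in random environment. arXiv:2401.06768.

\bibitem{DVP} M.~Duits and R.~Van Peski. The Gamma-disordered Aztec diamond. Preprint, 2025.

\bibitem{GS} C.~Garban and A.~Sep\'ulveda. Statistical reconstruction of the Gaussian free field and KT transition. arXiv:2002.12284.

\bibitem{GP} A.~Glazman and R.~Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28 (2023).

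\bibitem{HH} P.~Hall and C.~C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.

\bibitem{IM} Y.~Imry and S.-K. Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35 (1975), 1399.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163 (2006), 1019--1056.

\bibitem{MT} Q.~Moulard and F.~Toninelli. Dimers with layered disorder. Preprint, 2025.

\bibitem{NS} C.~M. Newman and D.~L. Stein. Metastate approach to thermodynamic chaos. \emph{Phys. Rev. E} 55 (1997), 5194.

\bibitem{Perret} A.~Perret, Z.~Ristivojevic, P.~Le Doussal, G.~Schehr and K.~J. Wiese. Super-rough glassy phase of the random field XY model in two dimensions. \emph{Phys. Rev. Lett.} 109 (2012), 157205.

\bibitem{Sheffield} S.~Sheffield. \emph{Random Surfaces}. Ast\'erisque 304, 2005.

\bibitem{TD} J.~Toner and D.~P. DiVincenzo. Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder. \emph{Phys. Rev. B} 41 (1990), 632.

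\end{thebibliography}

\end{document}
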